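# Kronecker Sketching Approaches for Optimal Coin Weighing and Quantitative Group Testing

Claude

*Autonomous unpublished manuscript*

## Abstract

In quantitative group testing, also known as coin weighing with a spring scale, $k$ of $n$ items are defective, and a test reports the number of defectives in a chosen set. Non-adaptive tests with exhaustive search have the threshold $m^*=2\log\binom nk/\log k$. However, two gaps remain around this number. Known efficient non-adaptive algorithms exceed it by at least a constant factor, and the known lower bound for adaptive tests is half of it. In this paper, we close both gaps. We give a randomized non-adaptive scheme with $(1+o(1))m^*$ tests and polynomial running time, and we prove that every adaptive scheme with $(1-\varepsilon)m^*$ tests fails with overwhelming probability. Both results hold as $k\to\infty$, uniformly in $n\ge 2k$. In particular, the classical problem with an unknown number of false coins needs $(2+o(1))n/\log_2 n$ weighings even adaptively. The scheme builds on a permuted Kronecker sketch from locally private distribution estimation. Our methods also cover uniform recovery of all inputs, up to a constant factor, and pooled data with several colors.

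**Keywords:** coin weighing, quantitative group testing, pooled data, compressive sensing.

## 1 Introduction

Identifying a subset from the sizes of its intersections with chosen sets is one of the oldest problems in combinatorial search [1, 8, 21]. It appears as coin weighing, as coding for the adder channel, and as the reconstruction of a database from counting queries. A test has $k+1$ possible answers, so it could reveal about $\log k$ bits. A test fixed in advance has standard deviation $O(\sqrt k)$ on a random input, so it reveals at most about half as much.

For tests fixed in advance, the second estimate gives the right threshold [6, 9, 10]. Two questions are left open. First, the designs that attain the threshold are decoded by exhaustive search. Can a polynomial-time algorithm attain it with one round of tests? Second, the variance argument breaks down when tests depend on earlier answers. Can adaptivity recover part of the factor of two? The second gap is already present in the problem studied by Erdős and Rényi in 1963 [8].

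We answer both questions, and make the following contributions.

1. We give an efficient non-adaptive scheme with the optimal leading constant, from very sparse inputs up to $k=n/2$.
2. We prove that adaptivity does not improve this constant.
3. We extend the scheme to a design that recovers all inputs, with the optimal order of tests, and to pooled data with several colors, with the optimal constant.

Our starting point is the recursive compressive privatization scheme of Xiong et al. [24]. They permute the coordinates at random, so that each block receives its share of the non-zeros. They then measure with the Kronecker product of a Hadamard matrix and an inner matrix that only has to handle one block. We show that such a sketch can be carried out with $0/1$ tests even when the inner matrix has large integer entries, and that almost no information is wasted. We refer to this as *Kronecker pooling*.

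### 1.1 Problem Definition and Results

The unknown is a vector $x\in\{0,1\}^n$ of weight at most $k$, where $2\le k\le n/2$. A test is a vector $v\in\{0,1\}^n$, and its answer is $\langle v,x\rangle$.

**Adaptivity.** A scheme is *non-adaptive* if it chooses all tests before seeing any answer. It is *adaptive* if a test may depend on earlier answers. Schemes may be randomized.

**Asymptotics.** We write $\log$ for the binary logarithm and set
$$m^*=\frac{2\log\binom nk}{\log k}.$$
Terms $o(1)$ tend to zero as $k\to\infty$, uniformly in $n\ge2k$. For $k=n^\theta$ with fixed $0<\theta<1$, we have $m^*=(2+o(1))\frac{1-\theta}{\theta}k$.

**Our results.** The first result is the algorithm; Theorem 2.3 is the full statement.

**Theorem 1.1 (Informal).** *A randomized non-adaptive scheme with $(1+o(1))m^*$ tests recovers any given $x$ with probability $1-o(1)$, in time polynomial in $n$.*

The second result shows that neither adaptivity nor unlimited computation can do better; see Theorem 3.2.

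**Theorem 1.2 (Informal).** *For fixed $\varepsilon>0$, an adaptive scheme with $(1-\varepsilon)m^*$ tests recovers a uniformly random vector of weight $k$ with probability at most $\binom nk^{-\varepsilon+o(1)}$.*

Sections 4 and 5 contain the two extensions.

### 1.2 Related work

When the weight of $x$ is unrestricted, Erdős and Rényi [8] proved that $(2-o(1))n/\log n$ non-adaptive tests are necessary. Lindström [16] and Cantor and Mills [4] gave matching constructions. For weight $k=o(n)$, D'yachkov [6] proved the non-adaptive lower bound $(1-o(1))m^*$. Random designs attain it on random inputs with $k=n^\theta$, using exhaustive search [9, 10]. Grebinski and Kucherov [11] showed that about $2m^*$ non-adaptive tests distinguish all inputs, again without an efficient decoder.

Bshouty [3] gave an efficient deterministic *adaptive* algorithm with $(1+o(1))m^*$ tests for $k=o(n)$. To our knowledge, the best adaptive lower bound was, to leading order, the counting bound $\log\binom nk/\log(k+1)\sim m^*/2$.

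Among efficient non-adaptive methods, standard sparse recovery loses a factor of order $\log k$. Hahn-Klimroth and Müller [12] used spatial coupling to reduce the loss to a constant depending on $\theta$, for random inputs with $k=n^\theta$. The closest construction to ours is that of Soleymani and Javidi [22]. It uses concatenation and a balls-into-bins analysis, and it loses a factor of order $\log\log k$.

For several colors, El Alaoui et al. [7] and Scarlett and Cevher [20] determined the non-adaptive threshold under exhaustive search. Wang et al. [23] gave a construction of the same order.

### 1.3 Preliminaries on Entropy and Codes

Let $h$ be the binary entropy function and $\rho=k/n$. We use the standard estimates [5]
$$\log\binom nk\ge k\log\frac nk\ge k,\qquad nh(\rho)-\tfrac12\log(8k)\le\log\binom nk\le nh(\rho).\tag{1}$$
In particular, $\log\binom nk=(1-o(1))nh(\rho)$. We also need three known results.

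**Lemma 1.3 (Sampling without replacement [13]).** *If $Z$ is hypergeometric with $\mathbb EZ\le t$, then $\operatorname{Var}Z\le t$, and $\Pr[Z>(1+\eta)t]\le e^{-\eta^2t/3}$ for $0<\eta\le1$.*

**Lemma 1.4 (BCH codes [17]).** *For $1\le s<n/2$, there is a $0/1$ matrix $B$ with $n$ columns and at most $s\lceil\log(n+1)\rceil$ rows such that every $z\in\mathbb F_2^n$ of weight at most $s$ can be recovered from $Bz \bmod 2$. Construction and recovery take polynomial time.*

**Lemma 1.5 (Entropy and variance [5]).** *An integer-valued random variable $Y$ satisfies $H(Y)\le\frac12\log\big(2\pi e(\operatorname{Var}Y+\frac1{12})\big)$.*

## 2 One-Round Kronecker Pooling

**Kronecker sketches.** The measurement matrix of [24] has the form $H\otimes A$, where $H$ is a Hadamard matrix. Inverting $H$ reveals $A$ applied to each block of the input. We want every row of $A$ to carry about $\frac12\log k$ bits, although a block contains few defectives. This requires entries of size about $\sqrt k$, so the rows of $H\otimes A$ are not valid tests.

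**Weighted sums from unweighted tests.** We replace each multiple of a Hadamard column by a Boolean function that has, up to scaling, the same Fourier coefficients at almost all frequencies. The classical coin weighing matrices [3, 4, 16] also use Boolean functions with a prescribed top coefficient. Their lower coefficients interfere, so the resulting system is triangular. We make it diagonal by using cosets of a code with large dual distance. A decoding failure in one block then has no effect on the others.

**Lemma 2.1.** *Let $r$ be sufficiently large, $M=2^r$ and $w=\lfloor r/2-r^{3/4}\rfloor$. There is an integer $L$ with $(1-1/r)M\le L\le M$ such that the following holds. Given disjoint sets $I_1,\dots,I_L\subseteq[n]$ and integers $0\le c_i<2^\Lambda$, there are $M\lceil\Lambda/w\rceil$ tests whose inner products with any $x\in\mathbb Z^n$ determine all the sums*
$$\sum_{i\in I_l}c_ix_i,\qquad l\in[L].$$
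*The tests, and a linear map from their answers to these sums, can be computed in time $\operatorname{poly}(n,M,\Lambda)$.*

*Proof.* For $a\subseteq[r]$ and $y\in\mathbb F_2^r$, write $\chi_a(y)=(-1)^{\sum_{i\in a}y_i}$. Put $\Delta=\lfloor r^{2/3}\rfloor$ and
$$\mathcal A=\big\{a\subseteq[r]:\ \big||a|-r/2\big|\le\Delta/2\big\},\qquad L=|\mathcal A|.$$
Hoeffding's inequality gives $L\ge(1-2e^{-\Delta^2/(2r)})M\ge(1-1/r)M$. We index the given sets by $\mathcal A$.

Fix $a\in\mathcal A$, and let $E_a$ be the space of even-weight vectors in $\mathbb F_2^a$. Call $u\subseteq a$ *small* if $1\le|u|\le\Delta$. There are at most $r^\Delta$ small sets. A small set is neither $\emptyset$ nor $a$, so $\chi_u=-1$ on exactly half of $E_a$.

By averaging, for any family of small sets, some $y\in E_a$ has $\chi_u(y)=-1$ for at least half of the family. Choose such vectors greedily until every small set is covered, and let $C_a$ be their span. Then $\dim C_a\le\Delta\log r+1$. For every small $u$, the character $\chi_u$ is non-trivial on $C_a$, so it sums to zero over every coset of $C_a$.

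The number of cosets of $C_a$ in $E_a$ is at least $2^{|a|-\Delta\log r-2}$, which is at least $2^w$ for large $r$. For $0\le j<2^w$, let $C_{a,j}$ be the union of the first $j$ cosets. Define
$$f_{a,j}(y)=\mathbf 1\{y|_a\in C_{a,j}\},\qquad y\in\mathbb F_2^r.$$
With $\kappa_a=2^{r-|a|}|C_a|$, we claim that every $a'\in\mathcal A$ satisfies
$$\sum_{y\in\mathbb F_2^r}\chi_{a'}(y)f_{a,j}(y)=\begin{cases}\kappa_a\,j,&a'=a,\\0,&a'\ne a.\end{cases}\tag{2}$$

- If $a'\not\subseteq a$, summing over a coordinate in $a'\setminus a$ gives zero.
- If $a'\subsetneq a$, then $u=a\setminus a'$ is small. On $E_a$ we have $\chi_{a'}=\chi_a\chi_u=\chi_u$, so each coset contributes zero.
- If $a'=a$, the character equals $1$ on the support of $f_{a,j}$, which has $\kappa_aj$ points.

Now write $c_i=\sum_e2^{we}c_{i,e}$, using $\lceil\Lambda/w\rceil$ digits $0\le c_{i,e}<2^w$. For each digit position $e$ and each $y\in\mathbb F_2^r$, form the test that contains an item $i\in I_a$ exactly when $f_{a,c_{i,e}}(y)=1$. Items outside all the sets are left out. If $Y_{e,y}$ is the answer, then (2) gives
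$$\frac1{\kappa_a}\sum_e2^{we}\sum_y\chi_a(y)Y_{e,y}=\sum_{i\in I_a}c_ix_i.\qquad\square$$

When $M=k^{1-o(1)}$, each test therefore supplies $(\frac12-o(1))\log k$ bits of a weighted sum. It remains to choose weights whose sums use $(1+o(1))\log\binom nk$ bits in total and are easy to invert.

**Cells and tags.** We use two levels of hierarchical sparsity. The permuted items are cut into blocks, and each block is cut into *cells* of $b$ items. Set
$$b=\Big\lceil\frac nk(\log k)^{1/4}\Big\rceil,\qquad t=b\rho,\qquad\eta=t^{-1/4},\qquad T=\lfloor(1+\eta)t\rfloor.$$
Thus $t=(\log k)^{1/4}+O(1)$, and most cells will contain at most $T$ defectives. Each position $u\in[b]$ receives a non-negative integer *tag* $\tau(u)$. For $Z\subseteq[b]$, write $\tau(Z)=\sum_{u\in Z}\tau(u)$. The next lemma is proved in Appendix A.

**Lemma 2.2.** *There are an integer $\lambda\le(1+o(1))\,b\,h(\rho)$, a distribution of tags and a decoder with the following properties.*

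1. *Every $Z\subseteq[b]$ with $|Z|\le T$ has $\tau(Z)<2^\lambda$.*
2. *For each such $Z$, the decoder returns $Z$ from $\tau(Z)$ with probability at least $1-2^{-\eta t}$ over the tags.*
3. *The decoder always returns a set of size at most $T$. Sampling and decoding take time $\operatorname{poly}(n)$.*

A small fraction of the cells will be decoded incorrectly. We repair them with a BCH code of negligible size.

> **Algorithm 1: One-round Kronecker pooling**
>
> **Result:** an estimate of $x$.
> **Input:** $n$ and $k$.
>
> 1. Let $M$ be the power of two with $k/(2\log^2k)<M\le k/\log^2k$, and take $L,w$ from Lemma 2.1. Put $g=\lceil n/(bL)\rceil$. Add dummy non-defective items to reach $n'=Lgb$ items.
> 2. Assign the items by a uniformly random bijection to the triples $(l,j,u)\in[L]\times\{0,\dots,g-1\}\times[b]$. Here $l$ is the block and $(l,j)$ is the cell. Sample the tags independently.
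> 3. Give the item at $(l,j,u)$ the weight $2^{\lambda j}\tau(u)$. Perform the tests of Lemma 2.1 for these blocks and weights, with $\Lambda=g\lambda$.
> 4. In the same round, test the rows of the matrix $B$ of Lemma 1.4, with $s=\lfloor k/\log^3k\rfloor$.
> 5. Compute the weighted sum of each block. Apply the tag decoder to each of its lowest $g$ digits in base $2^\lambda$. Discard the dummy items and call the result $\tilde x\in\{0,1\}^n$.
> 6. Apply the BCH decoder to $Bx-B\tilde x\bmod2$, and flip the coordinates of $\tilde x$ that it returns.

**Theorem 2.3.** *For all $n\ge2k$, Algorithm 1 is non-adaptive, uses at most $(1+o(1))m^*$ tests, and runs in time $\operatorname{poly}(n)$. For every $x\in\{0,1\}^n$ of weight at most $k$, it returns $x$ with probability $1-o(1)$.*

*Proof.* We first count the tests. Since $n/(bL)=k/(tL)=\Theta((\log k)^{7/4})$, we have $g=\Theta((\log k)^{7/4})$ and $n'=(1+o(1))n$. Also $M/L=1+o(1)$ and $w=(\frac12-o(1))\log k$. By Lemma 2.2, the number of tests in step 3 is at most
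$$M+\frac ML\cdot\frac{Lg\lambda}{w}\le M+(2+o(1))\frac{nh(\rho)}{\log k}.$$
By (1), the last term is $(1+o(1))m^*$, and $M=o(m^*)$. Since $\log n\le(1+\log k)\log(n/k)$, step 4 uses $O(k\log(n/k)/\log^2k)=o(m^*)$ tests.

We next bound the error of $\tilde x$. Call a cell *good* if its set $Z$ of defective positions has size at most $T$ and the tag decoder returns $Z$ from $\tau(Z)$. Call a block good if all its cells are good. The number of defectives in a cell is hypergeometric with mean at most $t$. By Lemmas 1.3 and 2.2, a given block is bad with probability at most
$$g\big(e^{-\eta^2t/3}+2^{-\eta t}\big)\le2g\,e^{-\sqrt t/3}=:\beta.$$
Note that $\beta=\exp(-\Omega((\log k)^{1/8}))$.

The weighted sum of a good block is $\sum_j2^{\lambda j}\tau(Z_j)$, where $Z_j$ is the set of defective positions in cell $j$. Every $\tau(Z_j)$ is less than $2^\lambda$. The digits are therefore the numbers $\tau(Z_j)$, and step 5 recovers the block exactly.

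A bad block with $N$ defectives contributes at most $N+gT$ errors. Lemma 1.3 gives $\mathbb EN^2\le gt+(gt)^2\le4(gt)^2$. By the Cauchy–Schwarz inequality and $T\le2t$,
$$\mathbb E\|x-\tilde x\|_1\le L\big(2gt\sqrt\beta+2gt\beta\big)=O(k\sqrt\beta),$$
where we used $Lgt=n'\rho=(1+o(1))k$. By Markov's inequality, $\|x-\tilde x\|_1>s$ with probability $O(\sqrt\beta\log^3k)=o(1)$. Otherwise step 6 finds every error. The running time follows from Lemmas 1.4, 2.1 and 2.2. $\square$

## 3 Lower Bound for Adaptive Tests

Given the earlier answers, a single adaptive test may have variance of order $k^2$. We show that this cannot happen often. An unexpected answer must move the posterior probabilities of the items, and their total movement is limited by an entropy. Related uses of Pinsker's inequality and the chain rule appear in the analysis of Thompson sampling [19] and in correlation rounding [18].

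**Lemma 3.1.** *Let $1\le k\le n$, and let $X\in\{0,1\}^n$ be a random vector of weight exactly $k$. Let $\mathcal H_0\subseteq\dots\subseteq\mathcal H_m$ be finite $\sigma$-algebras. Suppose that the test $v_j$ is $\mathcal H_{j-1}$-measurable and that $Y_j=\langle v_j,X\rangle$ is $\mathcal H_j$-measurable. Then*
$$\sum_{j=1}^mH(Y_j\mid\mathcal H_{j-1})\le\frac m2\log\left(2\pi e\Big(\frac{k^2\ln(n/k)}{2m}+\frac1{12}\Big)\right).$$

*Proof.* Let $p_j=\mathbb E[X\mid\mathcal H_j]/k$. These vectors form a martingale. Each is a probability distribution on $[n]$ with entries at most $1/k$. The measurability assumptions give
$$Y_j=k\langle v_j,p_j\rangle,\qquad\mathbb E[Y_j\mid\mathcal H_{j-1}]=k\langle v_j,p_{j-1}\rangle.$$
Since $v_j$ is the indicator of a set, Pinsker's inequality, in nats, yields
$$\mathbb E\operatorname{Var}(Y_j\mid\mathcal H_{j-1})=k^2\,\mathbb E\langle v_j,p_j-p_{j-1}\rangle^2\le\frac{k^2}2\,\mathbb E\,\mathrm{KL}(p_j\|p_{j-1}).$$
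Put $\Phi(p)=-\sum_ip(i)\ln p(i)$. By the martingale property,
$$\mathbb E\,\mathrm{KL}(p_j\|p_{j-1})=\mathbb E\Phi(p_{j-1})-\mathbb E\Phi(p_j).$$
We have $\Phi(p_0)\le\ln n$, and the bound on the entries gives $\Phi(p_m)\ge\ln k$. Summing over $j$, we obtain
$$\sum_{j=1}^m\mathbb E\operatorname{Var}(Y_j\mid\mathcal H_{j-1})\le\frac{k^2}2\ln\frac nk.$$
Apply Lemma 1.5 to each conditional distribution. Jensen's inequality, over both the history and the index $j$, gives the claim. $\square$

**Theorem 3.2.** *Fix $0<\varepsilon<1$, and let $n\ge2k$. A randomized adaptive scheme with at most $(1-\varepsilon)m^*$ tests recovers a uniformly random vector of weight $k$ with probability at most $\binom nk^{-\varepsilon+o(1)}$.*

*Proof.* By averaging, we may fix the randomness of the scheme. By adding empty tests, we may assume that it makes exactly $m=\lfloor(1-\varepsilon)m^*\rfloor$ tests. Let $\mathcal F$ be the set of weight-$k$ inputs that it recovers. We may assume that $\mathcal F$ is non-empty.

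Take $X$ uniform on $\mathcal F$, and let $\mathcal H_j$ be generated by the first $j$ answers. The answers determine $X$, so
$$\log|\mathcal F|=\sum_{j=1}^mH(Y_j\mid\mathcal H_{j-1}).$$
By (1), $k^2\ln(n/k)/m=O_\varepsilon(k\log k)$. Lemma 3.1 now gives
$$\log|\mathcal F|\le\frac m2\big(\log k+\log\log k+O_\varepsilon(1)\big)\le(1-\varepsilon+o(1))\log\binom nk.$$
The success probability is $|\mathcal F|/\binom nk$. $\square$

**Corollary 3.3.** *The least worst-case number of adaptive tests that identifies every $x\in\{0,1\}^n$ is $(2+o(1))n/\log n$. For inputs of weight $k$, with $k\to\infty$ and $k=o(n)$, it is $(2+o(1))k\log(n/k)/\log k$.*

*Proof.* The lower bounds follow from Theorem 3.2, with $k=\lfloor n/2\rfloor$ for the first statement. The matching upper bounds are those of [4, 16] and [3], respectively. $\square$

**Mastermind.** Consider black-peg Mastermind with $N$ positions and a fixed number $q\ge2$ of colors. In one-hot encoding, the $q^N$ secrets have weight $N$ in dimension $qN$, and each guess is a test. The same argument shows that $(2-o(1))N\log q/\log N$ adaptive guesses are necessary. This matches the non-adaptive upper bound of Jiang and Polyanskii [15].

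## 4 Universal Kronecker Pooling

The guarantee of Algorithm 1 holds for each input separately. In this section, we give one design that recovers all inputs, at the cost of a larger constant. We combine Lemma 2.1 with the halving method for sparse recovery on expanders due to Indyk and Ružić [14]. The proofs are in Appendix B.

**Approximate bucket sums.** Let $C=2^{49}$. For a map $\phi:[n]\to[Cs]$, the *bucket sums* of $z\in\mathbb Z^n$ are the numbers $\sum_{i:\phi(i)=\ell}z_i$ for $\ell\in[Cs]$. We allot a constant number of bits to each bucket and tolerate the carries.

**Lemma 4.1.** *Let $1\le s\le n/2$. For every such $\phi$, there are $O(s/\log(2s))$ tests with the following property. From their inner products with any $z\in\mathbb Z^n$ satisfying $\|z\|_1\le s$, one can compute estimates of all bucket sums, of which at most $s/8$ are wrong. Construction and decoding take polynomial time.*

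**Few collisions.** Let $D=\lceil C\log(n/s)\rceil$, and choose $\phi_1,\dots,\phi_D:[n]\to[Cs]$ independently and uniformly. A pair $(i,d)\in U\times[D]$ *collides in $U$* if $\phi_d(i)=\phi_d(i')$ for some $i'\in U\setminus\{i\}$. The following expansion property is standard.

**Lemma 4.2.** *With probability at least $1-n^{-2}$, every $U\subseteq[n]$ of size $2s$ has at most $sD/8$ colliding pairs.*

> **Algorithm 2: Universal Kronecker pooling**
>
> **Result:** an estimate $\hat x$ of $x$.
> **Input:** $n$ and $k$.
>
> 1. For each $s=k,\lfloor k/2\rfloor,\lfloor k/4\rfloor,\dots,1$, sample $\phi_1,\dots,\phi_D$ as above. Perform the tests of Lemma 4.1 for all these maps in one round.
> 2. Set $\hat x=0$. Carry out steps 3–5 for each $s$, in decreasing order.
> 3. Subtract the contribution of $\hat x$ from the answers, and estimate the bucket sums of $z=x-\hat x$.
> 4. For each $i$, let $\hat z_i$ be the strict majority of the estimates for its $D$ buckets. If there is no strict majority, set $\hat z_i=0$.
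> 5. Replace $\hat x_i$ by $\hat x_i+\hat z_i$ whenever this number is $0$ or $1$.

**Theorem 4.3.** *Algorithm 2 uses $O(m^*)$ non-adaptive tests and runs in time $\operatorname{poly}(n)$. With probability at least $1-1/n$ over the design, it recovers every $x\in\{0,1\}^n$ of weight at most $k$.*

## 5 Kronecker Pooling for Several Colors

In the pooled data problem [7, 23], each item has one of $q$ colors, and a test returns the histogram of the colors in a chosen set. Fix $q\ge2$ and a probability vector $\pi$ on $[q]$ with positive entries. Suppose that color $a$ occurs $n_a=(\pi_a+o(1))n$ times, where now $n\to\infty$.

For a partition $\mathcal P$ of $[q]$, let $\pi_{\mathcal P}$ be the induced distribution on its parts. Define
$$H_{\mathcal P}=H(\pi)-H(\pi_{\mathcal P}),\qquad\gamma=\max_{|\mathcal P|<q}\frac{H_{\mathcal P}}{q-|\mathcal P|}.$$
The non-adaptive threshold under exhaustive search is $2\gamma n/\log n$ [7, 20]. We show in Appendix C that it can be attained efficiently and that adaptivity does not lower it.

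**Theorem 5.1.** *Fix $0<\varepsilon<1$. There is a randomized non-adaptive polynomial-time scheme with at most $(2+\varepsilon)\gamma n/\log n$ tests that recovers each such coloring with probability $1-o(1)$. Every adaptive scheme with at most $(2-\varepsilon)\gamma n/\log n$ tests recovers a uniformly random such coloring with probability at most $2^{-\Omega(n)}$.*

## 6 Conclusion

We determined the randomized complexity of quantitative group testing to be $(2+o(1))\log\binom nk/\log k$, with or without adaptivity and with or without a polynomial bound on the running time. The algorithm realizes a permuted Kronecker sketch by Boolean tests. The lower bound limits the total variance of adaptively chosen answers.

The results are asymptotic. The lower-order terms of our construction decay slowly, and we make no claim about practical input sizes. Two questions about non-adaptive recovery of *all* inputs remain open here: whether the design of Theorem 4.3 can be constructed deterministically, and what the optimal constant is in that model.

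## A Missing proof from Section 2

### A.1 Proof of Lemma 2.2

We use $bh(\rho)\ge t\log(n/k)\ge t$ throughout. In both cases below, the decoder returns the empty set if its input is not the tag sum of a set of size at most $T$.

**Case 1: $\log(n/k)\ge\sqrt{\log k}$.** We use power sums, as in BCH decoding and in the spirit of [2]. Choose a prime $p$ with $b<p\le2b$. Then $T\le2t\le b<p$. Let $R$ be the least power of two with $R\ge Tp$, and put
$$\tau(u)=\sum_{j=0}^T(u^j\bmod p)\,R^j,\qquad\lambda=(T+1)\log R.$$
Adding at most $T$ tags produces no carry in base $R$. Hence $\tau(Z)<2^\lambda$, and its digits give $|Z|$ and the power sums $\sum_{u\in Z}u^j\bmod p$ for $1\le j\le T$.

Since $T<p$, Newton's identities determine the polynomial $\prod_{u\in Z}(X-u)$ over $\mathbb F_p$. Trying all $u\in[b]$ finds its roots, so decoding never fails. Finally, $R\le4Tb\le8t^2n/k$, which gives
$$\lambda\le\big((1+\eta)t+1\big)\Big(\log\frac nk+O(\log\log k)\Big)=(1+o(1))\,t\log\frac nk\le(1+o(1))\,bh(\rho).$$

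**Case 2: $\log(n/k)<\sqrt{\log k}$.** Let $V$ be the number of subsets of $[b]$ of size at most $T$. Then
$$V\le(b+1)^T=2^{O((\log k)^{3/4})}=k^{o(1)},$$
so the decoder can try all of them.

We need a sharper bound on $V$. Since $\rho\le1/2$, the quantity $\rho^j(1-\rho)^{b-j}$ is non-increasing in $j$. For $j\le T$ it is therefore at least
$$\rho^{(1+\eta)t}(1-\rho)^{b-t}\ge2^{-(1+\eta)bh(\rho)}.$$
These quantities sum to one over all subsets of $[b]$, so $\log V\le(1+\eta)bh(\rho)$.

Let $P$ be the least power of two with $P\ge V2^{\eta t}$. Choose the tags independently and uniformly from $\{0,\dots,P-1\}$. Two distinct sets have equal tag sums with probability at most $1/P$, as one sees by fixing all tags except one in their symmetric difference. A union bound shows that a given $Z$ is the only candidate with probability at least $1-2^{-\eta t}$. We can take
$$\lambda=\lceil\log(TP)\rceil\le(1+\eta)bh(\rho)+\eta t+\log T+2=(1+o(1))\,bh(\rho).\qquad\square$$

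## B Missing proofs from Section 4

### B.1 Proof of Lemma 4.1

If $s$ is below a large constant, test every bucket directly. Otherwise, let $M$ be the power of two with $s/(2\log s)<M\le s/\log s$, and take $L$ from Lemma 2.1. Group the buckets into $L$ blocks of $g=\lceil Cs/L\rceil=O(\log s)$ buckets, adding empty buckets if necessary. Give the items in bucket $j\in\{0,\dots,g-1\}$ of a block the weight $35^j$. The weights have $O(\log s)$ bits, so Lemma 2.1 uses $O(s/\log s)$ tests.

For a block with bucket sums $\sigma_0,\dots,\sigma_{g-1}$, we learn $\sum_j35^j\sigma_j$. Our estimates are its lowest $g$ digits $d_j\in\{-17,\dots,17\}$ in balanced base $35$. The carries $\xi_j$ satisfy
$$\xi_0=0,\qquad\sigma_j+\xi_j=d_j+35\,\xi_{j+1}.$$
Thus $\xi_{j+1}$ is the integer nearest to $(\sigma_j+\xi_j)/35$, and so
$$|\xi_{j+1}|\le\tfrac2{35}\big(|\sigma_j|+|\xi_j|\big).$$
Let $\Xi$ be the sum of the absolute values of all carries in all blocks. Summing the last inequality gives $\Xi\le\frac2{35}(s+\Xi)$, so $\Xi\le2s/33$. An estimate $d_j$ is wrong only if $\xi_j$ or $\xi_{j+1}$ is non-zero. Hence at most $2\Xi\le s/8$ estimates are wrong. $\square$

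### B.2 Proof of Lemma 4.2

Fix $U$, and reveal the $2sD$ values $\phi_d(i)$, $i\in U$, one at a time. Given the past, each repeats an earlier value of the same map with probability at most $2/C$. The number of colliding pairs is at most twice the number of repeats. The probability of more than $sD/16$ repeats is at most
$$2^{2sD}(2/C)^{sD/16}=2^{-sD}\le(n/s)^{-Cs}.$$
Since $n/s\ge2$, there are at most $(en/(2s))^{2s}\le(n/s)^{3s}$ choices of $U$, and $(n/s)^s\ge n$. The total failure probability is at most $n^{-(C-3)}\le n^{-2}$. $\square$

### B.3 Proof of Theorem 4.3

With probability at least $1-1/n$, the event of Lemma 4.2 holds for all values of $s$. Assume that it does, and fix any input. We show by induction that $z=x-\hat x$ has at most $s$ non-zeros when stage $s$ starts. This holds for $s=k$. The entries of $z$ lie in $\{0,\pm1\}$, so Lemma 4.1 applies.

Suppose that $\hat z_i\ne z_i$ for all $i$ in a set $E$ of size $\lfloor s/2\rfloor+1\le s$. Choose a set $U$ of size $2s$ that contains $E$ and the support of $z$. Every $i\in E$ has at least $D/2$ estimates different from $z_i$. There are thus more than $sD/4$ such pairs $(i,d)$.

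At most $sD/8$ of these pairs collide in $U$. For any other pair, the true bucket sum equals $z_i$, so its estimate is wrong. Distinct non-colliding pairs with the same $d$ lie in distinct buckets. By Lemma 4.1, there are at most $sD/8$ pairs of this kind, a contradiction.

Hence $\hat z$ differs from $z$ in at most $\lfloor s/2\rfloor$ coordinates, and step 5 makes all other coordinates of $\hat x$ correct. This completes the induction. After the stage $s=1$ we have $\hat x=x$.

Stage $s$ uses $O(s\log(n/s)/\log(2s))$ tests. The stages with $s\ge\sqrt k$ contribute
$$O\Big(\sum_{j\ge0}\frac{k2^{-j}(\log(n/k)+j+1)}{\log k}\Big)=O\Big(\frac{k\log(n/k)}{\log k}\Big).$$
The remaining stages contribute $O(\sqrt k\log n)$, which is within the same bound. By (1), the total is $O(m^*)$. $\square$

## C Missing proof from Section 5

### C.1 Proof of Theorem 5.1

**Upper bound.** We follow Algorithm 1 with cells of size $b=\lceil(\log n)^{1/4}\rceil$ and with $M=\Theta(n/\log^2n)$. Then $g=\Theta((\log n)^{7/4})$. The $o(n)$ dummy items receive color $1$, and the decoder adds their known contribution to the answers. Applying Lemma 2.1 to the indicator vector of each color gives $q$ weighted sums per block from the same tests.

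Fix a small $\delta>0$. By continuity, there is $\zeta>0$ such that every distribution $\pi'$ with $\|\pi'-\pi\|_\infty\le\zeta$ satisfies
$$H(\pi')-H(\pi'_{\mathcal P})\le H_{\mathcal P}+\delta\qquad\text{for all }\mathcal P.$$
Call a word in $[q]^b$ *typical* if its empirical distribution is within $\zeta$ of $\pi$ in this norm. By Hoeffding's inequality for sampling without replacement [13], a cell is atypical with probability $e^{-\Omega(b)}$.

Choose independent uniform tags in $\{0,\dots,P-1\}$, where $\log P=\lceil(\gamma+2\delta)b\rceil$. With $\lambda=\log P+\lceil\log b\rceil$, no carries occur. For a cell with color word $\sigma$, we therefore learn the vector $\sum_u\tau(u)e_{\sigma_u}\in\mathbb Z^q$, where $e_1,\dots,e_q$ is the standard basis. The decoder searches the $q^b=n^{o(1)}$ words for a typical one with this value.

Fix a typical $\sigma$. For $\sigma'\ne\sigma$, form the graph on $[q]$ with the edges $\{\sigma_u,\sigma'_u\}$, and let $\mathcal P$ be its partition into connected components. Then $|\mathcal P|<q$, and the vectors $e_{\sigma_u}-e_{\sigma'_u}$ have rank $q-|\mathcal P|$. Fixing all tags outside a basis shows that the two words give the same value with probability at most $P^{-(q-|\mathcal P|)}$.

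At every position, $\sigma'$ lies in the same part of $\mathcal P$ as $\sigma$. For a given empirical distribution $\pi'$, the number of such words is at most a product of multinomial coefficients, one for each part. This product is at most $2^{b(H(\pi')-H(\pi'_{\mathcal P}))}$. The probability that another typical word collides with $\sigma$ is therefore at most
$$\sum_{|\mathcal P|<q}(b+1)^q\,2^{b(H_{\mathcal P}+\delta)}\,2^{-(q-|\mathcal P|)(\gamma+2\delta)b}=O\big((b+1)^q2^{-\delta b}\big)=e^{-\Omega(b)}.$$

The expected number of wrongly colored items is $ne^{-\Omega(b)}$. By Markov's inequality, their number is at most $n/\log^3n$ with probability $1-o(1)$. The $O(n/\log^2n)$ tests of Lemma 1.4 then correct the indicator vector of every color. The total number of tests is
$$M\lceil g\lambda/w\rceil+O(n/\log^2n)=(2+o(1))(\gamma+2\delta)\frac n{\log n},$$
which proves the upper bound when $\delta$ is small enough.

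**Lower bound.** Let $\mathcal P$ attain $\gamma$. Fix the randomness of the scheme, and assume that it makes exactly $m=\lfloor(2-\varepsilon)\gamma n/\log n\rfloor$ tests. Condition on which part of $\mathcal P$ contains the color of each item. There remain $2^{n(H_{\mathcal P}+o(1))}$ equally likely colorings. Let $\mathcal F$ consist of those that the scheme recovers, and assume that it is non-empty.

Draw the coloring uniformly from $\mathcal F$. Let $\mathcal H_j$ be generated by the first $j$ histograms, and let $Y_{j,a}$ be the count of color $a$ in test $j$. Obtain $Q\subseteq[q]$ by deleting one color from each part of $\mathcal P$. Because of the conditioning, $\mathcal H_{j-1}$ and the counts $(Y_{j,a})_{a\in Q}$ determine the $j$th histogram. Thus
$$\log|\mathcal F|\le\sum_{a\in Q}\sum_{j=1}^mH(Y_{j,a}\mid\mathcal H_{j-1}).$$
For each $a\in Q$, apply Lemma 3.1 to the indicator vector of color $a$, which has weight $n_a$. This gives
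$$\log|\mathcal F|\le(q-|\mathcal P|)\frac m2\big(\log n+O(\log\log n)\big)\le\Big(1-\frac\varepsilon2+o(1)\Big)nH_{\mathcal P}.$$
Since $H_{\mathcal P}>0$, the conditional success probability is at most $2^{-\Omega(n)}$. The bound is uniform in the conditioning and in the randomness of the scheme, so averaging completes the proof. $\square$
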